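\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\q}{\mathsf q}
\newcommand{\qt}{\tilde{\mathsf q}}
\newcommand{\m}{\mathbf m}
\newcommand{\cc}{\mathbf c}
\newcommand{\ee}{\mathbf e}
\newcommand{\C}{\mathcal C}
\newcommand{\RV}{\mathrm{RV}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Percolation duality for all Boltzmann planar maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve Bernoulli site--bond percolation on Boltzmann planar maps with an arbitrary admissible weight sequence, bipartite or not. The disk function of the cluster is obtained from that of the map by an explicit change of variable. This gives the critical curve, and shows that the critical cluster is discrete stable with parameter
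\[\alpha'=\frac{2\alpha+3}{4\alpha-2}\]
if and only if the map is discrete stable with parameter $\alpha$. Curien and Richier proved the direct implication for bond percolation on bipartite maps. When the face degrees have finite variance or a pure power tail, we show that large critical clusters converge to the $\alpha'$-stable gasket, as conjectured for triangulations by Bernardi, Curien and Miermont. Finally, we compute the percolation probability of every infinite Boltzmann map, identify the law of the infinite cluster, and find the volume exponent of the critical cluster.
\end{abstract}

\section{Introduction and main results}

Let $\q=(q_k)_{k\ge1}$ be nonnegative numbers, with $q_k>0$ for some $k\geq3$. A rooted planar map $\m$ receives the weight $w_\q(\m)=\prod_f q_{\deg f}$, where $f$ runs over its faces. Odd degrees are allowed; we call $\q$ \emph{bipartite} if they all have weight zero. When the total weight is finite, $\q$ is \emph{admissible}, and normalizing defines the $\q$-Boltzmann map $M_\q$. Write $|\m|$ for the number of vertices. Then $M_\q$ is \emph{critical} if $\E|M_\q|^2=\infty$, and \emph{subcritical} otherwise.

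The \emph{typical degree} is the degree of the root face under the law of $M_\q$ biased by $|M_\q|$. As in \cite{CR}, $M_\q$ is \emph{discrete stable} with parameter $\alpha\in(1,2]$ if it is critical and its typical degree is in the domain of attraction of an $\alpha$-stable law. We call it \emph{pure} if moreover the tail of the typical degree is equivalent to a constant times $k^{-\alpha}$ (for $\alpha<2$), or its variance is finite (for $\alpha=2$). Critical triangulations and quadrangulations are pure with $\alpha=2$.

Let $W_k$ be the total weight of the maps whose root face has degree $k$, this face being left unweighted. The \emph{disk function}
\[G(z)=G_\q(z)=\sum_{k\ge0}W_kz^{-k-1}\]
is the Cauchy transform of a probability measure whose support is an interval $[c_-,c_+]$.

We open each vertex with probability $s$ and each edge with probability $p$, independently, where $(s,p)\in(0,1]^2\setminus\{(1,1)\}$. Bond percolation is the case $s=1$ and site percolation the case $p=1$. An edge is \emph{active} if it is open and so are its endpoints. The \emph{cluster} $\C$ is the component of the root edge in the graph of active edges; it is empty if the root edge is not active. Set
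\begin{equation}\label{eq:H}
H(\omega)=\omega+\frac{1-p}{p}\,G(\omega)-\frac{1-s}{G(\omega)},\qquad
\chi=|G'(c_+)|\left(\frac{1-p}{p}+\frac{1-s}{G(c_+)^2}\right)\in(0,\infty].
\end{equation}

\begin{theorem}\label{th:main}
Let $\q$ be any admissible weight sequence. Given that it is not empty, the cluster $\C$ of $M_\q$ is a $\qt$-Boltzmann map (conditioned to have an edge), and for large $\omega$
\begin{equation}\label{eq:main}
\sqrt{sp}\;G_{\qt}\big(\sqrt{p/s}\,H(\omega)\big)=G_\q(\omega).
\end{equation}
\begin{enumerate}
\item If $\chi>1$, then $\C$ is subcritical and $|\C|$ has an exponential tail.
\item If $\chi=1$, then $\C$ is critical. It is discrete stable if and only if $M_\q$ is. In that case the parameter $\alpha$ of $M_\q$ lies in $[3/2,2]$, and that of $\C$ is
\[\alpha'=\frac{2\alpha+3}{4\alpha-2}\in[7/6,3/2].\]
\item If $\chi<1$, then $\C$ is critical. It is discrete stable with parameter $\alpha$ if and only if $M_\q$ is.
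\end{enumerate}
In the last two cases, $\C$ is pure whenever $M_\q$ is.
\end{theorem}

\begin{remark}
The main theorem of Curien and Richier \cite[Theorem 1]{CR} treats $s=1$ and bipartite discrete stable maps with $\alpha>3/2$. It gives the direct implications, up to slowly varying corrections. Theorem~\ref{th:main} needs no parity or regularity assumption, and covers site and mixed percolation. By Proposition~\ref{prop:class} below, $\chi$ is finite, so that a phase transition occurs, exactly when $M_\q$ is critical and its typical degree has a finite moment of order $3/2$. This includes some maps at the self-dual point $\alpha=\alpha'=3/2$.
\end{remark}

Our second result is the metric form of the duality. Let $\mathcal S_{\alpha'}$ be the stable gasket of Curien, Miermont and Riera \cite{CMR}.

\begin{theorem}\label{th:gasket}
Let $M_\q$ be pure discrete stable with parameter $\alpha\in(3/2,2]$, and let $\chi=1$. Let $\C_n$ be the cluster conditioned to have $n$ vertices, with its graph distance $d$ and its uniform measure. There is a constant $K>0$ such that
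\[\big(\C_n,\ Kn^{-1/(2\alpha')}\,d\big)\xrightarrow[n\to\infty]{(d)}\mathcal S_{\alpha'}\]
for the Gromov--Hausdorff--Prokhorov topology.
\end{theorem}

In particular, critical site and bond clusters of triangulations converge to $\mathcal S_{7/6}$, as conjectured in \cite{BCM}. The limit theorem of \cite{CMR} is restricted to bipartite maps, so we extend it to non-bipartite maps in the dense phase (Proposition~\ref{prop:gasket}).

When $\q$ is critical, $M_\q$ conditioned to have $n$ vertices converges locally, as $n\to\infty$, to the \emph{infinite $\q$-Boltzmann map} \cite{Ste}. This map is one-ended and its faces are finite. Let $\P_\infty$ be the annealed law of percolation on it. Define
\begin{equation}\label{eq:hpm}
\omega_+=\inf\{\omega>c_+:H'(\omega)>0\},\quad \omega_-=\sup\{\omega<c_-:H'(\omega)>0\},\quad h_\pm=H(\omega_\pm).
\end{equation}

\begin{theorem}\label{th:plane}
For every critical weight sequence $\q$,
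\begin{equation}\label{eq:theta}
\theta:=\P_\infty(|\C|=\infty)=p\,\sqrt{(1-\chi)_+}\;\sqrt{\frac{h_+-h_-}{c_+-c_-}}\;\frac{3h_++h_-}{3c_++c_-}.
\end{equation}
\begin{enumerate}
\item If $\chi>1$, then $|\C|$ has an exponential tail.
\item If $\chi=1$ and $M_\q$ is discrete stable with parameter $\alpha$, then
$\P_\infty(|\C|\ge n)\approx n^{-\frac{2\alpha-3}{2\alpha+3}}$.
\item If $\chi<1$, then given $|\C|=\infty$, the cluster is the infinite $\qt$-Boltzmann map.
\end{enumerate}
\end{theorem}

\begin{remark}
Thus, whenever there is a phase transition, $\theta$ vanishes at criticality with the exponent $\beta=1/2$, whatever the weights. For bipartite $\q$, the formula reads $\theta=p\sqrt{(1-\chi)_+}\,(h_+/c_+)^{3/2}$. Quadrangulations have $c_+^2=8$, $G(c_+)=c_+/6$ and $G'(c_+)=-1/2$. So on the uniform infinite planar quadrangulation,
\[\theta_{\rm site}=\frac{\sqrt{(9s-5)_+(1+3s)^3}}{16},\qquad \theta_{\rm bond}=\frac{\sqrt{(3p-1)_+(1+5p)^3}}{12\sqrt3\,p}.\]
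For site percolation on triangulations and $s\geq1/2$, we get
\[\theta=3^{-1/2}\sqrt{2s-1}\,\kappa^{3/2}\big(\sqrt3-\kappa^3+2s-1\big),\qquad \kappa=\cos\big(\tfrac23\arccos\sqrt s\big).\]
After conditioning the root edge to be active, this has the same leading term at $s=1/2$ as the formula of M\'enard \cite[Theorem 1]{Men}. (The January 2022 version of that formula has $s(2s-1)$ where ours has $(2s-1)^{3/2}\kappa^{3/2}$.)

We do not treat face percolation, and Theorem~\ref{th:gasket} is not proved with slowly varying corrections.
\end{remark}

\paragraph{Context.}
Percolation thresholds of random maps were first found by peeling; see \cite{AC,MN,Cur}, and \cite{BC} for site percolation on half-planar Boltzmann maps. Bernardi, Curien and Miermont \cite{BCM} showed that clusters of triangulations are Boltzmann maps, and obtained their exponents by analytic combinatorics. Curien and Richier \cite{CR} combined this point of view with peeling. M\'enard \cite{Men} obtained $\beta=1/2$ and the volume exponent $1/7$ for site percolation on infinite triangulations. The value $\beta=1/2$ goes back to Kazakov \cite{Kaz} in the physics literature.

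Our starting point is that percolation acts diagonally on the partition functions of maps with a simple boundary. These are the free cumulants of $G$ \cite{BIPZ,BGF}. Consequently, bond percolation is a free convolution with a semicircle law, and site percolation is a free compression \cite{NS}. We use no result of free probability, but our study of $H$ follows the method of Biane \cite{Bia}. The alternative between a square-root edge and a preserved edge exponent appears for deformed Wigner matrices in \cite{LS}. We take the island decomposition from \cite{BCM}, the use of a marked face and of two-boundary partition functions in the infinite map from \cite{Men}, and the re-rooting argument from Le Gall \cite{LG}. The latter is suggested for such extensions in \cite{CMR}.

Section~\ref{sec:maps} classifies weight sequences through $G$. Sections~\ref{sec:perco}, \ref{sec:gasket} and \ref{sec:plane} prove Theorems~\ref{th:main}, \ref{th:gasket} and \ref{th:plane}. The last two sections are independent of each other.

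\medskip\noindent\textbf{Notation.}
The letter $K$ denotes a positive finite constant that may change from line to line. We write $x_n\approx y_n$ if $x_n/y_n$ is slowly varying, and $f\in\RV_\rho$ if $f$ is regularly varying \emph{at $0^+$} with index $\rho$. We use freely Karamata's theorems and the monotone density theorem \cite[Chapter 1]{BGT}. They imply that, for a finite measure $dN$ on $(0,\infty)$ and $0\le\rho<b$,
\begin{equation}\label{eq:stieltjes}
N\in\RV_\rho\iff \eps\mapsto\int\frac{dN(t)}{(\eps+t)^b}\ \text{ is in }\RV_{\rho-b},
\end{equation}
and that the integral is then equivalent to $K\eps^{-b}N(\eps)$. Sizes are always restricted to values of positive probability.

\section{Boltzmann maps}\label{sec:maps}

\subsection{Partition functions}

Fix an admissible $\q$. Let $W_k(u)$ and $G(z,u)$ be defined as above with an extra weight $u\in(0,1]$ per vertex. We omit $u$ when $u=1$. Opening the root edge into a digon shows that the maps with at least one edge have total weight $Z(u)=W_2(u)-u^2$. We have $Z'(1)<\infty$, and our definition of criticality, $Z''(1)=\infty$, agrees with the usual one \cite[Section 4]{BCM}.

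By Euler's formula, the disk function with face weights $a_k$ and vertex weight $t$ is $\sqrt t\,G_{\mathsf a(t)}(z/\sqrt t)$, where $\mathsf a(t)_k=t^{k/2-1}a_k$. So results stated at $u=1$ transfer to other vertex weights.

We need two classical facts. Let $Q(x)=\sum_kq_kx^{k-1}$. First \cite{BDG,Mie,Budd}, there are power series $R(u)\geq u$ and $S(u)$ with nonnegative coefficients, finite on $[0,1]$, such that
\begin{equation}\label{eq:RS}
W_k'(u)=\av{x^k}_u,\qquad S=\av{Q(x)}_u,\qquad R=u+\sqrt R\av{Q(x)\cos\vartheta}_u .
\end{equation}
Here $\av{\cdot}_u$ is the average over a uniform $\vartheta\in[0,\pi]$, with $x=S+2\sqrt R\cos\vartheta$. The series $R$ and $S$ count labelled trees, and $S\equiv0$ exactly when $\q$ is bipartite. Put $c_\pm(u)=S\pm2\sqrt R$ and $\sigma_u(z)=(z-c_+(u))(z-c_-(u))$. Then
\begin{equation}\label{eq:mixture}
\partial_uG(z,u)=\sigma_u(z)^{-1/2},\qquad G(z)=\int_0^1\sigma_u(z)^{-1/2}\,du,
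\end{equation}
with the branch $\sqrt{\sigma_u(z)}\sim z$ at infinity. Second, the formula for maps with two boundaries \cite[Section 3.2]{Eyn} can be written
\begin{equation}\label{eq:cyl}
\partial_{q_k}G(z,u)=\frac1{2\pi\sqrt{\sigma_u(z)}}\int_{c_-(u)}^{c_+(u)}\frac{x^{k-1}\sqrt{-\sigma_u(x)}}{z-x}\,dx .
\end{equation}
Each coefficient of the right side is a polynomial in $R$ and $S$, so the formula holds for infinitely supported $\q$ by monotone convergence.

Let $\iota=1$ if $\q$ is bipartite and $\iota=0$ otherwise. For continuous $\psi$, Laplace's method gives, uniformly for $u$ near $1$,
\begin{equation}\label{eq:laplace}
\av{x^j\psi(\vartheta)}_u=K(u)\,c_+(u)^jj^{-1/2}\big(\psi(0)+(-1)^j\iota\,\psi(\pi)+o(1)\big),
\end{equation}
with $K(u)$ positive and continuous. By \eqref{eq:RS}, it follows that $\sum_kq_k\av{|x|^{k-1}}_1<\infty$. In particular $Q$ converges on $\{|z|<c_+\}$.

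\subsection{The cut}

The next two lemmas are versions of the one-cut lemma of \cite{BBG}. Set
\[b_\pm(u)=1-\av{Q'(x)(1\pm\cos\vartheta)}_u.\]

\begin{lemma}\label{lem:ends}
For $0<u<1$ we have $c_\pm'(u)=\pm1/(\sqrt R\,b_\pm)$ and $0<b_+\le b_-\le2$. The sequence $\q$ is critical if and only if $b_+(1)=0$. If $\q$ is not bipartite, then $b_-(1)>0$.
\end{lemma}

\begin{proof}
Differentiate the last two equations of \eqref{eq:RS}. Use $2\partial_ux=c_+'(1+\cos\vartheta)+c_-'(1-\cos\vartheta)$ and the integration by parts $\av{F(x)\cos\vartheta}=2\sqrt R\av{F'(x)\sin^2\vartheta}$. This gives
\[b_+c_+'+b_-c_-'=0,\qquad \sqrt R\,(b_+c_+'-b_-c_-')=2.\]
The formula for $c'_\pm$ follows, and $b_+>0$ because $c_+'>0$. Every $\av{x^j\cos^i\vartheta}$ is a polynomial in $S$ and $\sqrt R$ with nonnegative coefficients. Hence $b_++b_-\le2$, and $b_--b_+=2\av{Q'(x)\cos\vartheta}$ is nonnegative and nondecreasing in $u$. It is positive when $S>0$. Finally, $W_2'=S^2+2R$, so $Z''(1)=\infty$ if and only if $c_+'(1^-)=\infty$.
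\end{proof}

Thus the intervals $[c_-(u),c_+(u)]$ increase with $u$. By \eqref{eq:mixture}, $G$ is the Cauchy transform of a mixture of arcsine laws on these intervals. Since $|c'_\pm|$ is bounded below, $G(c_\pm)$ is finite. If $\q$ is not bipartite, then $c_-'$ is bounded near $u=1$, so $|G'(c_-)|=\infty$.

\begin{lemma}\label{lem:cut}
The function $G$ extends analytically from above across $(c_-,c_+)$. On this interval, $\Im G(x+i0)<0$ and $2\Re G(x+i0)=x-Q(x)$.
\end{lemma}

\begin{proof}
Differentiate Tutte's equation $W_l=\sum_kq_kW_{l+k-2}+\sum_{i+j=l-2}W_iW_j$ in $u$, and sum against $z^{-l}$. This gives $2G(z)/\sqrt{\sigma(z)}=\av{(x-Q(x))/(z-x)}$. For $|z|<c_+$ off the cut, it reads
\[2G(z)=z-Q(z)+\sqrt{\sigma(z)}\,\Big(\av{\tfrac{Q(z)-Q(x)}{z-x}}-1\Big).\]
The last factor is analytic in the disc and real on its diameter. The sign of $\Im G$ comes from \eqref{eq:mixture}.
\end{proof}

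\subsection{Classification of weight sequences}

Define $U(\delta)=1-u$, where $u$ is such that $\delta=c_+-c_+(u)$. In the bipartite case, the following criteria are close to those of \cite[Section 2]{CR}.

\begin{proposition}\label{prop:class}
Let $\q$ be admissible.
\begin{enumerate}
\item For small $\eps$, $G''(c_++\eps)\ge K\eps^{-1/2}$. The quantity $\eps^{3/2}G''(c_++\eps)$ has a finite limit as $\eps\to0$, which is zero if and only if $\q$ is critical.
\item For $\alpha\in(1,2]$, the following are equivalent: $M_\q$ is discrete stable with parameter $\alpha$; $U\in\RV_\alpha$; $G''(c_++\cdot)\in\RV_{\alpha-5/2}$. The map is pure if and only if either function is equivalent to a constant times a power.
\item $|G'(c_+)|<\infty$ if and only if $\q$ is critical and the typical degree has a finite moment of order $3/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
View $b_+$ as a function of $\delta$. Lemma~\ref{lem:ends} gives $U'=\sqrt R\,b_+$. With $\varrho=b_+/b_-\in(0,1]$, it also gives
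\[\frac{db_+}{d\delta}=\frac12\av{Q''(x)(1+\cos\vartheta)\big(1-\varrho+(1+\varrho)\cos\vartheta\big)}_u .\]
This is at least $\frac12\av{Q''(x)(\cos\vartheta+\cos^2\vartheta)}_u$, which is bounded below near $u=1$. Hence $U'(\delta)\geq K\delta$. By \eqref{eq:mixture},
\begin{equation}\label{eq:GU}
G''(c_++\eps)\sim K\int\frac{dU(\delta)}{(\eps+\delta)^{5/2}},
\end{equation}
since the right side diverges. Assertion 1 follows, because $U'$ is bounded and $U'(0^+)=\sqrt{R(1)}\,b_+(1)$.

The law of the typical degree is proportional to $\mu_k=q_kW_k'(1)\sim Kq_kc_+^kk^{-1/2}$. The ratio $\varrho$ converges as $u\to1$, so \eqref{eq:laplace} yields
\begin{equation}\label{eq:bmu}
\frac{db_+}{d\delta}\sim K\sum_kk^2\mu_k\,(1-\delta/c_+)^k .
\end{equation}
(If $\sum k^2\mu_k<\infty$, both sides tend to positive constants.) The typical degree is in the $\alpha$-stable domain of attraction if and only if $\sum_{k\le n}k^2\mu_k\approx n^{2-\alpha}$, that is, if and only if \eqref{eq:bmu} is in $\RV_{\alpha-2}$. For critical $\q$, this is equivalent to $U\in\RV_\alpha$, by integrating twice in one direction and by the monotone density theorem in the other. Also, $U\in\RV_\alpha$ with $\alpha>1$ forces criticality. Now \eqref{eq:GU} and \eqref{eq:stieltjes} give assertion 2. Each step preserves pure powers.

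Finally, by \eqref{eq:GU}, $|G'(c_+)|<\infty$ if and only if $\int_0\delta^{-3/2}b_+\,d\delta<\infty$. This means that $\q$ is critical and $\int_0\delta^{-1/2}db_+<\infty$. By \eqref{eq:bmu}, the last condition is $\sum k^{3/2}\mu_k<\infty$.
\end{proof}

\section{Percolation and simple boundaries}\label{sec:perco}

\subsection{The cluster is a Boltzmann map}

Say that a map has a \emph{simple boundary} of length $k$ if its root face is bounded by a simple cycle of length $k$. The map with one edge and two vertices is excluded. Let $\widehat W_k(u)$ be the total weight of these maps, counting only internal faces and giving weight $u$ only to internal vertices.

An \emph{island} is such a map with a percolation configuration on its internal vertices and edges, in which no internal edge touching the boundary is active. Boundary vertices count as open. Let $I_k(u)\le\widehat W_k(u)$ be the total weight of the islands of perimeter $k$, including the probability of the configuration, and put $J_k(u)=p^{k/2}I_k(u)$.

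As in \cite{BCM,CR}, cutting along the cluster decomposes a percolated map bijectively into its cluster $\cc$ and one island for each face of $\cc$. Hence, for every $\cc$ with at least one edge,
\begin{equation}\label{eq:island}
\sum_{\m}u^{|\m|}w_\q(\m)\,\P(\C=\cc\mid\m)=(su)^{|\cc|}\prod_{f}J_{\deg f}(u).
\end{equation}
At $u=1$, the right side is $s^2w_{\qt}(\cc)$ with $\tilde q_k=s^{k/2-1}J_k(1)$. So $\qt$ is admissible and $\C$ is a $\qt$-Boltzmann map. We have $\tilde q_k>0$ whenever $q_k>0$, and $\qt$ is bipartite if and only if $\q$ is.

\subsection{The exact solution}

Let $\widetilde W_l(u)$ be the disk partition functions for face weights $J(u)$ and vertex weight $su$. Set
\[\Gamma(y,u)=\sum_{l\geq0}p^{-l/2}\,\widetilde W_l(u)\,y^{-l-1},\qquad A(y,u)=\sum_{k\ge1}p^{k/2}J_k(u)\,y^{k-1}.\]
Then $\Gamma(y)=\sqrt{sp}\,G_{\qt}(\sqrt{p/s}\,y)$, and Section~\ref{sec:maps} applies to $\Gamma$ after rescaling. In particular, on the interior of the cut of $\Gamma(\cdot,u)$,
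\begin{equation}\label{eq:cutGamma}
2\Re\Gamma(x+i0,u)=px-A(x,u).
\end{equation}
Define
\[\phi_u(g)=\frac{1-p}{p}g-\frac{(1-s)u}{g},\quad H(\omega,u)=\omega+\phi_u(G(\omega,u)),\quad \Omega(y,u)=y-\phi_u(\Gamma(y,u)).\]

\begin{proposition}\label{prop:sub}
If $\Im y>0$ then $\Im\Omega(y,u)>0$. If $\Im y\neq0$ or $|y|$ is large, then
\begin{equation}\label{eq:sub}
\Gamma(y,u)=G(\Omega(y,u),u),\qquad H(\Omega(y,u),u)=y .
\end{equation}
At $u=1$, the cut of $\Gamma$ is the interval $[h_-,h_+]$ of \eqref{eq:hpm}. The function $\Omega$ maps $(h_+,\infty)$ onto $(\omega_+,\infty)$ and $(-\infty,h_-)$ onto $(-\infty,\omega_-)$. Moreover:
\begin{itemize}
\item if $\chi\le1$, then $\omega_+=c_+$ and $H'(c_+)=1-\chi$;
\item if $\chi>1$, then $\omega_+>c_+$ and $H'(\omega_+)=0\ne H''(\omega_+)$;
\item if $\q$ is not bipartite, then $\omega_-<c_-$ and $H'(\omega_-)=0\neq H''(\omega_-)$.
\end{itemize}
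\end{proposition}

\begin{proof}
In a map with a boundary, the root edge is either a bridge or lies on a unique simple cycle of the boundary. An arbitrary map with a boundary hangs at each vertex of this bridge or cycle. This gives the classical relation \cite{BIPZ}
\begin{equation}\label{eq:K}
z=\mathcal K(G(z,u)),\qquad \mathcal K(g)=\frac ug+g+\sum_{k\ge1}\widehat W_k(u)\,g^{k-1},
\end{equation}
for large $z$.

Now take a map with a simple boundary of length $k$, and fill its internal faces with islands. We obtain, exactly once, each percolated map with a simple boundary of length $k$ whose boundary is active. Such a boundary has $k$ \emph{distinct} edges, and the rest of the configuration is unconstrained. The total weight is therefore $p^k\widehat W_k(u)$, boundary vertices being unweighted. A factor $p^{k/2}$ comes from the outer sides of the boundary edges, and the others are included in $J$. So the simple-boundary partition function for face weights $J(u)$ and vertex weight $su$ equals $p^{k/2}\widehat W_k(u)$.

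Applying \eqref{eq:K} to these weights gives, for large $y$,
\[y=\frac{su}{\Gamma}+\frac\Gamma p+\sum_k\widehat W_k(u)\,\Gamma^{k-1}=\mathcal K(\Gamma)+\phi_u(\Gamma).\]
Thus $\Omega=\mathcal K(\Gamma)$, which is \eqref{eq:sub} near infinity. Since $\phi_u$ preserves the open lower half-plane, $\Im\Omega>\Im y$ when $\Im y>0$. So \eqref{eq:sub} extends off the real axis.

Let $u=1$. On $(c_+,\infty)$, both $G$ and $-1/G$ have a positive second derivative; for $-1/G$, this is the Cauchy--Schwarz inequality $GG''>2G'^2$. So $H'$ increases strictly from $1-\chi$ to $s$.

Let $h$ be the right end of the cut of $\Gamma$. On $(h,\infty)$ we have $\Omega'=1+\phi'(\Gamma)|\Gamma'|\geq1$, so $\Omega$ maps this interval onto some $(\omega,\infty)$. There $\Gamma\circ\Omega^{-1}$ is an analytic continuation of $G$. As $G''(c_+)=\infty$, we get $\omega\ge c_+$. Also $H'=1/\Omega'>0$ on $(\omega,\infty)$. If $\omega>c_+$ and $H'(\omega)>0$, then $\Gamma=G\circ H^{-1}$ would be analytic at $h$, contradicting $\Gamma''(h)=\infty$. Hence $\omega=\omega_+$ and $h=h_+$.

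The left end follows by symmetry in the bipartite case. Otherwise the same argument applies: $H''<0$ on $(-\infty,c_-)$, and both $G'$ and $\Gamma'$ blow up at the left ends of their cuts. In particular $H'(c_-)=-\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

Formula \eqref{eq:main} is \eqref{eq:sub} at $u=1$. Differentiating $\Gamma\circ H=G$ twice, with $H'=1+\phi'(G)G'$, gives
\[\Gamma''(H(\omega))=\frac{G''-\phi''(G)\,G'^3}{H'^3}(\omega).\]
If $\chi\le1$, then $G'$ is bounded near $c_+$ while $G''\to\infty$. Setting $f(\eps)=H(c_++\eps)-h_+$, we get
\begin{equation}\label{eq:second}
\Gamma''(h_++f(\eps))\sim\frac{G''(c_++\eps)}{f'(\eps)^3},\qquad f''(\eps)\sim KG''(c_++\eps).
\end{equation}

\smallskip\noindent\emph{Supercritical case $(\chi<1)$.}
Here $f'(0)=1-\chi>0$. Since $|G'(c_+)|<\infty$, the sequence $\q$ is critical. All the claims follow from \eqref{eq:second} and Proposition~\ref{prop:class}.

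\smallskip\noindent\emph{Critical case $(\chi=1)$.}
Now $f(0)=f'(0)=0$. Let $\bar f(\eta)=\Omega(h_++\eta)-c_+$ be the inverse function of $f$. It is concave with $\bar f'(0)=\infty$, and $-\bar f''=(f''/f'^3)\circ\bar f$. So \eqref{eq:second} becomes
\begin{equation}\label{eq:inverse}
G''(c_++\eps)\sim Kf''(\eps),\qquad \Gamma''(h_++\eta)\sim-K\bar f''(\eta).
\end{equation}
The duality thus amounts to inverting $f$.

If $\qt$ were subcritical, we would have $-\bar f''(\eta)\sim K\eta^{-3/2}$. Then $f''=(-\bar f''/\bar f'^3)\circ f$ would have a finite limit at $0$, contradicting Proposition~\ref{prop:class}. So $\qt$ is critical.

Suppose that $f''\in\RV_{\alpha-5/2}$. As $f''$ is integrable, $\alpha\ge3/2$. Then $f'\in\RV_{\alpha-3/2}$ and $f\in\RV_{\alpha-1/2}$, so $-\bar f''$ is regularly varying with index
\[\frac{(\alpha-\frac52)-3(\alpha-\frac32)}{\alpha-\frac12}=\alpha'-\frac52 .\]
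If $f''$ is equivalent to a constant times a power, integrability forces $\alpha>3/2$, and $-\bar f''$ is of the same form.

Conversely, suppose that $-\bar f''\in\RV_{\alpha'-5/2}$ with $\alpha'\in(1,2]$. As $\bar f'(0)=\infty$, we have $\alpha'\le3/2$. Then $\bar f'\in\RV_{\alpha'-3/2}$ and $\bar f\in\RV_{\alpha'-1/2}$. The same computation gives $f''\in\RV_{\alpha-5/2}$ with $\alpha=(2\alpha'+3)/(4\alpha'-2)\geq3/2$. The bound $f''\geq K\eps^{-1/2}$ forces $\alpha\le2$. Since $\alpha\mapsto\alpha'$ is an involution, Proposition~\ref{prop:class} concludes.

\smallskip\noindent\emph{Subcritical case $(\chi>1)$.}
By Proposition~\ref{prop:sub}, near $h_+$ both $\Omega$ and $\Gamma=G\circ\Omega$ are convergent power series in $\sqrt{y-h_+}$ with a nonzero linear term. So $\Gamma''(h_++\eta)\sim K\eta^{-3/2}$, and $\qt$ is subcritical.

In $\Gamma(x+i0)+\Gamma(x-i0)$ the odd powers cancel, so by \eqref{eq:cutGamma} the series $A$ is analytic at $h_+$. By Pringsheim's theorem, its radius of convergence exceeds $h_+$. The system \eqref{eq:RS} for $\qt$ is therefore analytic near its solution at $u=1$. By the proof of Lemma~\ref{lem:ends}, its Jacobian is a nonzero multiple of $b_+(1)b_-(1)>0$. So the series $R$ and $S$ of $\qt$ are analytic at $u=1$. By Pringsheim's theorem again, they converge for some $u>1$. Hence $\E[u^{|\C|}]<\infty$ for some $u>1$.\qed

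\section{Scaling limit of the critical cluster}\label{sec:gasket}

By Theorem~\ref{th:main}, the cluster in Theorem~\ref{th:gasket} is pure discrete stable with parameter $\alpha'<3/2$. In the bipartite case, we conclude by \cite[Theorem 1.1]{CMR}. Otherwise we apply the following result to $\qt$.

\begin{proposition}\label{prop:gasket}
Let $\q$ be non-bipartite, with $M_\q$ pure discrete stable of parameter $\alpha\in(1,3/2)$. Then $M_\q$ conditioned to have $n$ vertices, with distances multiplied by $Kn^{-1/(2\alpha)}$ for a suitable $K$, converges in law to $\mathcal S_\alpha$ for the Gromov--Hausdorff--Prokhorov topology.
\end{proposition}

The usual difficulty with non-bipartite maps is that the label increments in the coding tree are not centred. When $\alpha<3/2$ no centring is needed, because the increments turn out to be absolutely summable along branches.

We recall the limit from \cite{LGM,CMR}. Let $X$ be the normalized excursion of a spectrally positive $\alpha$-stable process, with jumps $\delta_i$ at times $t_i$. Let $B_i$ be independent Brownian bridges. The label process is the continuous version of
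\begin{equation}\label{eq:Z}
\mathcal Z_t=\sum_{i:\,t_i\le t}\sqrt{\delta_i}\,B_i\Big(\delta_i^{-1}\big(\inf\nolimits_{[t_i,t]}X-X_{t_i-}\big)_+\Big).
\end{equation}
For $r<t$, write $r\sim t$ if $X_{r-}=\inf_{[r,t]}X=X_t$. Put
\[\mathfrak z(r,t)=\mathcal Z_r+\mathcal Z_t-2\max\big(\min\nolimits_{[r,t]}\mathcal Z,\ \min\nolimits_{[0,r]\cup[t,1]}\mathcal Z\big).\]
Then $\mathcal S_\alpha$ is the quotient of $[0,1]$ by the largest pseudo-distance $D^*\le\mathfrak z$ that vanishes on the pairs $r\sim t$. It carries the image of Lebesgue measure. By its re-rooting invariance \cite{CMR}, if $V,V'$ are independent and uniform on $[0,1]$, then
\begin{equation}\label{eq:reroot}
D^*(V,V')\overset{(d)}=\mathcal Z_V-\min\mathcal Z.
\end{equation}

\subsection{Coding by a labelled tree}

We use the bijection of \cite{BDG,Mie}, arranged as in \cite{JS}. Let $R=R(1)$ and $S=S(1)$. Give a closed path with steps in $\{-1,0,1\}$ the weight $w=R^{\#\text{down steps}}S^{\#\text{level steps}}$. Consider the following branching process with two types.
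\begin{itemize}
\item An $R$-node is a \emph{leaf} with probability $1/R$. Otherwise it carries a closed path of length $k$ ending with a down step, each such path having probability $q_kw/R$.
\item An $S$-node carries a closed path of length $k-1$, each such path having probability $q_kw/S$.
\end{itemize}
In both cases we call the path a \emph{face} of degree $k$. The children of the node are, in order, one $R$-node per down step and one $S$-node per level step. The label of a child is that of its parent plus the height of the path after the step.

A Boltzmann map pointed at a vertex $v_*$ is coded either by the tree of a non-leaf $R$-node, or by the trees of two $S$-nodes. The $R$-nodes in depth-first order are the labelled corners of the mobile in contour order. Each of them projects to a vertex of the map, and the following hold.
\begin{itemize}
\item[(B1)] The leaves are in bijection with the vertices other than $v_*$. An $R$-node projects to the same vertex as its last child.
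\item[(B2)] The distance from an $R$-node to $v_*$ is its label, minus the minimal label of the $R$-nodes, plus one.
\item[(B3)] Two $R$-nodes with labels $l,l'$ are at distance at most $l+l'-2l''+2$, where $l''$ is the minimal label of the $R$-nodes in either cyclic interval between them.
\end{itemize}

The \emph{block} of an $R$-node consists of its face and of the faces of all $S$-nodes that descend from it through $S$-nodes only. Let $\xi$ be the number of $R$-nodes that the block produces. Let $\ell(1),\dots,\ell(\xi)$ be their relative labels, let $\ell(0)=0$, and let $\Delta=\max|\ell|$. The $R$-nodes descending from a given one form a Galton--Watson tree $T$ with offspring $\xi$, decorated by i.i.d.\ blocks.

The number $\lambda(T)$ of leaves satisfies $\E[u^{\lambda(T)}]=R(u)/R$. So the generating function $\varphi$ of $\xi$ satisfies $\varphi(x)-x=(1-u)/R$ at $x=R(u)/R$. By Lemma~\ref{lem:ends}, $R-R(u)\sim K(c_+-c_+(u))$. Proposition~\ref{prop:class} then gives $\varphi(x)-x\sim K(1-x)^\alpha$. Hence
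\[\E\xi=1,\qquad \P(\xi>k)\sim Kk^{-\alpha}.\]

For a constant $\varsigma>0$, let $\pi_k$ be the bounded-Lipschitz distance between two laws on $C[0,1]$: that of the linear interpolation of $k^{-1/2}\ell(k\,\cdot)$ given $\xi=k$, and that of $\varsigma$ times a Brownian bridge.

\begin{lemma}\label{lem:block}
For a suitable $\varsigma$, the following hold.
\begin{enumerate}
\item $\P(\Delta>y)\le Ky^{-2\alpha}$ and $\E[\xi;\Delta>y]\le Ky^{2-2\alpha}$.
\item $\lim_{\eps\to0}\limsup_{y\to\infty}y^{2\alpha}\,\P(\Delta>y,\ \xi\le\eps y^2)=0$.
\item $\E[\pi_\xi;\xi>y^2]=o(y^{-2\alpha})$ as $y\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The mean number of $S$-children of an $S$-node is $m=\av{Q'(x)}_1$, and $m<1$ by Lemma~\ref{lem:ends}. By \eqref{eq:laplace}, the degree of a face of either type has tail $O(k^{-\alpha})$. So a block has on average $O(m^j)$ faces at depth $j$.

Given the degree $k$, the steps of a face, apart from an imposed last step, are exchangeable. By Hoeffding's maximal inequality for sampling without replacement, the maximal absolute height $\Delta_f$ of the face exceeds $y$ with probability at most $Ke^{-y^2/(Kk)}$. Summing over dyadic ranges of $k$ gives
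\[\P(\Delta_f>y)\le Ky^{-2\alpha},\qquad \P(\Delta_f>y,\ \deg f\le\eps y^2)\le o_\eps(1)\,y^{-2\alpha},\]
where $o_\eps(1)\to0$ as $\eps\to0$.

If $\Delta>y$, then some face at some depth $j\ge0$ has $\Delta_f>y/(2(j+1)^2)$. A union bound gives the first estimate in 1, and the same estimate for the block of an $S$-node. The second follows from $\E[\xi;\Delta>y]\le y^2\P(\Delta>y)+\E[\xi;\xi>y^2]$.

Let $\mathcal E$ be the event that all the faces of the block have degree at most $\eps y^2$. The same union bound gives $\P(\Delta>y,\mathcal E)\le o_\eps(1)y^{-2\alpha}$. As $m<1$, the branching recursion for second moments bounds $\E[\xi^2;\mathcal E]$ by a constant times the truncated second moment of the degree, hence by $K(\eps y^2)^{2-\alpha}$. So $\P(\xi>y^2,\mathcal E)\le K\eps^{2-\alpha}y^{-2\alpha}$. It remains to study blocks with a face of degree larger than $\eps y^2$.

Consider the measure on blocks with one marked face. It is finite, and the marked faces of degree larger than $\eps y^2$ have mass $O((\eps y^2)^{-\alpha})$. Given the type of the marked face, the part of the block outside this face and its descendants is independent of them. So this part stays tight when the degree $k$ of the marked face tends to infinity.

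The marked face is a bridge of the walk with step probabilities $(\sqrt R,S,\sqrt R)/c_+$, so the frequencies of its steps converge to these values. Its level steps carry i.i.d.\ $S$-blocks. These produce a finite mean number of $R$-nodes. By the first estimate, their largest relative label is $o(\sqrt k)$ in probability, since $k\cdot k^{-\alpha}\to0$. The law of large numbers gives $\xi\sim Kk$ in probability, which proves 2.

For 3, take the first face of maximal degree. Condition on the block up to the order of the free steps of this face, each level step carrying its descendants. This determines $\xi$, and the order is uniform. On the typical event just described, the invariance principle for exchangeable variables \cite[Theorem 24.1]{Bil} shows that the heights, divided by $\sqrt k$, are close in law to a multiple of the Brownian bridge. Moreover the $R$-nodes are asymptotically evenly spread along the face, since each step produces $o(k)$ of them. So the conditional law of $\xi^{-1/2}\ell(\xi\,\cdot)$ is close to that of $\varsigma$ times a bridge, for a deterministic $\varsigma$. The bounded-Lipschitz distance is convex, so
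\[\E[\pi_\xi;\xi>y^2]\le K\eps^{2-\alpha}y^{-2\alpha}+o\big((\eps y^2)^{-\alpha}\big).\]
Letting $\eps\to0$ proves 3.
\end{proof}

\subsection{Convergence of the labels}

The \L ukasiewicz walk observed at the leaves is a centred random walk $Y$, with steps at least $-1$ and tail of order $k^{-\alpha}$. By the cyclic lemma, $j$ independent copies of $T$ have $n$ leaves in total with probability $\frac jn\P(Y_n=-j)$. The local limit theorem gives $\sup_i\P(Y_n=i)\le Kn^{-1/\alpha}$. One of the two halves of the walk must decrease by at least $j/2$, and $\E|Y_n|\le Kn^{1/\alpha}$. Hence also $\P(Y_n=-j)\le K/j$. We conclude that
\begin{equation}\label{eq:forest}
\P(\lambda(T)=n)\sim Kn^{-1-1/\alpha},\qquad \P\Big(\sum_{i\le j}\lambda(T_i)=n\Big)\le K\min\big(n^{-1},\,jn^{-1-1/\alpha}\big).
\end{equation}

Suppose that the map is coded by two $S$-nodes. Their blocks carry a number of copies of $T$ with finite mean. By \eqref{eq:forest}, this number stays tight under the conditioning, and all the copies but one have tight size. These additional nodes do not affect the limits below. So we may work with $T$ conditioned to have $n$ leaves.

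Let $N$ be its number of nodes and put $L=n^{1/(2\alpha)}$. By \cite{Kor12}, its \L ukasiewicz path, rescaled by $N$ in time and by $KL^2$ in space, converges to $X$. Its height divided by $L^{2\alpha-2}$ is tight, and its leaves are asymptotically uniform in depth-first order. Fix a large $h$, and work on the event that the height is less than $hL^{2\alpha-2}$.

Let $F\ge0$ be a function of the blocks on the ancestral line of a non-leaf node $v$, its own block included. The subtrees hanging off this line are independent copies of $T$. So \eqref{eq:forest} gives
\begin{equation}\label{eq:spine}
\E\Big[\sum_{v\text{ at height }i}F\ \Big|\ \lambda(T)=n\Big]\le KL^2\,\E\big[F(\widehat{\mathcal B}_1,\dots,\widehat{\mathcal B}_i,\mathcal B)\big].
\end{equation}
Here the blocks on the right are independent, $\mathcal B$ is an ordinary block, and the $\widehat{\mathcal B}$ are biased by $\xi$.

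\smallskip\noindent\emph{Small blocks.}
Put $y_j=2^{-j}L$, for those $j\geq 0$ with $y_j\ge1$. Call a node $j$-marked if $\Delta>y_j/2$. By Lemma~\ref{lem:block}, the number of $j$-marked blocks among $hL^{2\alpha-2}$ biased ones is binomial, with mean at most $Kh2^{j(2\alpha-2)}$. Let $N_j$ be six times this bound. The binomial exceeds $N_j$ with probability at most $2^{-N_j}$. By \eqref{eq:spine}, the expected number of $j$-marked nodes with more than $N_j$ $j$-marked strict ancestors is at most
\[KL^2\cdot hL^{2\alpha-2}\cdot y_j^{-2\alpha}\,2^{-N_j}=Kh\,2^{2\alpha j-N_j}.\]
This is summable in $j$. So, with probability tending to one as $j_0\to\infty$, uniformly in $n$, every branch satisfies
\[\sum_{v:\,\Delta_v\le y_{j_0}}\Delta_v\le\sum_{j\geq j_0}(N_j+1)\,y_j\le KhL\,2^{-j_0(3-2\alpha)}.\]
This is where $\alpha<3/2$ is used. For fixed $j_0$ and small $\eps$, \eqref{eq:spine} and Lemma~\ref{lem:block}(2) show that, with high probability, no node has both $\Delta>y_{j_0}$ and $\xi\le\eps L^2$. Thus the nodes with $\xi\le\eps L^2$ contribute at most $o_\eps(1)L$ to any label, with high probability.

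\smallskip\noindent\emph{Large blocks.}
The nodes with $\xi>\eps L^2$ correspond to the finitely many large jumps of $X$. Given the tree, their blocks are independent. By \eqref{eq:spine} and Lemma~\ref{lem:block}(3), the sum of $\pi_\xi$ over these nodes tends to zero in probability. So their label functions converge to independent bridges. The child of such a node that leads to a given descendant is read off from the running minimum of the \L ukasiewicz path after the jump. The corresponding running infimum of $X$ is continuous. So the contribution of these nodes converges uniformly to a multiple of the sum \eqref{eq:Z} restricted to large jumps.

\smallskip
Letting $\eps\to0$, the labels in depth-first order, divided by $KL$, converge in law to $\mathcal Z$ for the uniform topology, jointly with the convergence to $X$.

\subsection{Proof of Proposition~\ref{prop:gasket}}

Let $d_n(r,t)$ be the distance between the nodes of ranks $\lfloor Nr\rfloor$ and $\lfloor Nt\rfloor$, divided by the same $KL$. By (B3), the sequence $d_n$ is tight. Along a subsequence, we may assume that the three convergences hold almost surely, with $d_n\to D$ uniformly. The limit $D$ is a continuous pseudo-distance with $D\le\mathfrak z$.

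We claim that $D(r,t)=0$ if $r\sim t$. Almost surely, $X$ has the following properties \cite[Proposition 2.10]{Kor14}. Its local minima are distinct. Just before a jump time $r$, it takes values smaller than $X_{r-}$. No local minimum $t$ satisfies $r\sim t$ for a jump time $r<t$.

Splitting $[r,t]$ at one point if necessary, we may thus assume that $\inf_{[r+\eta,t-\eta]}X>X_t$ for all small $\eta>0$. We choose a node as follows.
\begin{itemize}
\item If $r$ is a jump time, take the node that makes this jump. In this case $X$ goes below $X_t$ just after $t$.
\item Otherwise, pick $r'\in(r,r+\eta)$ with $X_{r'}<\inf_{[r+\eta,t-\eta]}X$. Take the last node that minimizes the \L ukasiewicz path on $[Nr',N(r+\eta)]$. Its rescaled level has a limit strictly between $X_t$ and that infimum.
\end{itemize}
In both cases, for large $n$, the node has rank within $2\eta N$ of $Nr$, and its last descendant has rank within $2\eta N$ of $Nt$. By (B1), the two project to the same vertex. The claim follows by continuity of $D$. Hence $D\le D^*$.

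The vertex $v_*$ is uniform, and the leaves are asymptotically uniform among the nodes. So (B2) gives $D(V,V')\overset{(d)}=\mathcal Z_V-\min\mathcal Z$. By \eqref{eq:reroot} and $D\le D^*$, we get $D(V,V')=D^*(V,V')$ almost surely. Hence $D=D^*$ by continuity. The uniform convergence $d_n\to D^*$ and the uniformity of the leaves give the Gromov--Hausdorff--Prokhorov convergence.\qed

\section{Percolation on infinite Boltzmann maps}\label{sec:plane}

Throughout this section, $\q$ is critical. We compute the probability that the root edge is active, and the total probability of the finite nonempty clusters. Their difference is $\theta$.

\subsection{Finite clusters}

For $u<1$, let $\P_u$ give to $\m$ the probability $|\m|(|\m|-1)u^{|\m|-2}w_\q(\m)/Z''(u)$. This is a mixture of the laws conditioned on the number of vertices. As $u\uparrow1$, this number tends to infinity, so $\P_u\to\P_\infty$ locally.

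Set
\[\Sigma_c(z)=\frac1{\sqrt{(z-c_+)(z-c_-)}}\Big(\frac1{z-c_+}-\frac{\iota}{z-c_-}\Big),\]
and define $\Sigma_h$ likewise with $h_\pm$. The coefficient $[z^{-3}]\Sigma_c$ equals $(1+\iota)(3c_++c_-)/2$; let $\gamma$ be its inverse. By Lemma~\ref{lem:ends}, $c_-'/c_+'\to-\iota$. So \eqref{eq:mixture} gives $\partial_u^2G/Z''(u)\to\gamma\Sigma_c$ off the cut.

The event $\{\C=\cc\}$ is local. Differentiate \eqref{eq:island} twice and divide by $Z''(u)$. Products of first derivatives stay bounded, so they disappear in the limit. Taking for $\cc$ a cycle of length $k$ shows that $J_k^\infty=\lim J_k''(u)/Z''(u)$ exists. For general $\cc$, we obtain
\begin{equation}\label{eq:finitec}
\P_\infty(\C=\cc)=s^{|\cc|}\sum_fJ^\infty_{\deg f}\prod_{f'\neq f}J_{\deg f'}(1).
\end{equation}
Put
\[A^\infty(y)=\sum_kp^{k/2}J_k^\infty y^{k-1},\qquad \Gamma^\infty(y)=\gamma\,\Sigma_c(\Omega(y))\,\Omega'(y).\]

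\begin{lemma}\label{lem:lin}
As $u\uparrow1$, $\partial_u^2\Gamma/Z''(u)\to\Gamma^\infty$ uniformly on large circles. The series $A^\infty$ converges for $|y|<h_+$. On $(h_-,h_+)$,
\begin{equation}\label{eq:lin}
\Gamma^\infty(x+i0)+\Gamma^\infty(x-i0)=-A^\infty(x).
\end{equation}
\end{lemma}

\begin{proof}
Let $y_0$ be large, or of the form $x+i0$ with $x\in(h_-,h_+)$. In the second case, Lemma~\ref{lem:cut} shows that $\Omega$ extends analytically near $x$, with $\Im\Omega(y_0)>0$. In both cases $\omega_0=\Omega(y_0)$ is off the cut of $G$, and $H'(\omega_0)\ne0$ by \eqref{eq:sub}.

For $u$ near $1$, the function $H(\cdot,u)$ has a local inverse near $\omega_0$, defined on a fixed disc around $y_0$. Since $\Omega(\cdot,u)\to\Omega$ in the upper half-plane, this inverse continues $\Omega(\cdot,u)$. We may therefore differentiate the relations $\Gamma=G(\Omega,u)$ and $y=\Omega+\phi_u(\Gamma)$ twice in $u$. By \eqref{eq:mixture}, all the partial derivatives of $G$ involved stay bounded, except $\partial_u^2G$. Hence
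\[\partial_u^2\Gamma=\frac{(\partial_u^2G)(\Omega,u)}{H'(\Omega,u)}+O(1).\]
This proves the convergence on large circles, and also at $x+i0$.

The $\P_u$-probability that the root face of $\C$ has degree $k$ is $(J_k\widetilde W_k)''(u)/Z''(u)$. So $J_k''(u)/Z''(u)\le1/\widetilde W_k(u)$. By monotone convergence, the cut of $\Gamma(\cdot,u)$ tends to $[h_-,h_+]$. Fix $\eps>0$. By \eqref{eq:laplace} and monotonicity in $u$, for $u$ near $1$ we have $p^{-k/2}\widetilde W_k(u)\ge K(h_+-\eps)^k$ for all $k$ (all even $k$ if $\iota=1$). By dominated convergence, $\partial_u^2A/Z''(u)\to A^\infty$ on $\{|y|<h_+\}$. Differentiating \eqref{eq:cutGamma} twice gives \eqref{eq:lin}.
\end{proof}

Let $[h_-^g,h_+^g]$ be the cut, in the variable $y$, for face weights $J(1)$ and vertex weight $sg$. Set $\tau_g(y)=(y-h_+^g)(y-h_-^g)$ and
\[F_g(y)=\frac1{2\pi\sqrt{\tau_g(y)}}\int_{h_-^g}^{h_+^g}\frac{A^\infty(x)\sqrt{-\tau_g(x)}}{y-x}\,dx .\]
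Summing \eqref{eq:finitec} by means of \eqref{eq:cyl} gives, for $g\le1$,
\begin{equation}\label{eq:gf}
\E_\infty\big[g^{|\C|};0<|\C|<\infty\big]=p\,[y^{-3}]F_g
=\frac p{2\pi}\int_{h_-^g}^{h_+^g}A^\infty(x)\Big(x+\frac{h_+^g+h_-^g}2\Big)\sqrt{-\tau_g(x)}\,dx.
\end{equation}
To justify the exchange of sum and integral at $g=1$, note that the term of index $k$ is of order $p^{k/2}J_k^\infty h_+^kk^{-3/2}$, and that these terms sum to at most one. So $A^\infty\sqrt{-\tau_1}$ is integrable and Fubini's theorem applies.

By \eqref{eq:island} and Lemma~\ref{lem:lin}, the root edge is active with probability $\lim\widetilde W_2''(u)/Z''(u)=p[y^{-3}]\Gamma^\infty$. Therefore
\begin{equation}\label{eq:thetacoef}
\theta=p\,[y^{-3}](\Gamma^\infty-F_1).
\end{equation}

\subsection{The percolation probability}

\begin{lemma}\label{lem:RH}
We have
\[\Gamma^\infty-F_1=\gamma\sqrt{(1-\chi)_+}\,\sqrt{\frac{h_+-h_-}{c_+-c_-}}\ \Sigma_h.\]
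\end{lemma}

\begin{proof}
The function $\Psi=\sqrt{\tau_1}\,(\Gamma^\infty-F_1)$ is analytic off $[h_-,h_+]$ and vanishes at infinity. Across $(h_-,h_+)$, both $\sqrt{\tau_1}\,\Gamma^\infty$ and $\sqrt{\tau_1}\,F_1$ jump by $-iA^\infty\sqrt{-\tau_1}$, by \eqref{eq:lin} and Plemelj's formula. So $\Psi$ is analytic except at $h_\pm$.

Near these points we have $|\Im\Omega|\ge|\Im y|$, $|\Gamma|\ge K|\Im y|$ and $|\Gamma'|\le|\Im y|^{-2}$. Hence $|\Psi(y)|\le K|\Im y|^{-j}$ for some $j$. The sub-mean value inequality for $|\Psi|^{1/(2j)}$ turns this into $|\Psi(y)|\le K|y-h_\pm|^{-j}$. So the singularities are at most poles.

Let $y=h_++\eta$ with $\eta\downarrow0$. By dominated convergence, $\eta\sqrt{\tau_1}\,F_1\to0$. For the term $\eta\sqrt{\tau_1}\,\Gamma^\infty$ there are three cases.
\begin{itemize}
\item If $\chi<1$, then $\Omega'\to1/(1-\chi)$, and the term tends to $\gamma\sqrt{1-\chi}\sqrt{(h_+-h_-)/(c_+-c_-)}$.
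\item If $\chi=1$, it is of order $\eta^{3/2}\bar f(\eta)^{-3/2}\bar f'(\eta)$. By concavity this is at most $(\eta/\bar f(\eta))^{1/2}$, which tends to $0$.
\item If $\chi>1$, then $\Sigma_c(\Omega)$ is bounded and $\Omega'=O(\eta^{-1/2})$, so the term tends to $0$.
\end{itemize}
This determines the polar part at $h_+$. If $\q$ is not bipartite, the argument of the third case shows that there is no pole at $h_-$. If $\q$ is bipartite, $\Psi$ is even. Liouville's theorem concludes.
\end{proof}

Formula \eqref{eq:theta} follows from \eqref{eq:thetacoef} and Lemma~\ref{lem:RH}.

\subsection{End of the proof of Theorem~\ref{th:plane}}

\noindent\emph{Subcritical case $(\chi>1)$.}
Near $h_+$, the function $\Gamma^\infty$ is the derivative of a convergent power series in $\sqrt{y-h_+}$. By \eqref{eq:lin}, $A^\infty$ is analytic at $h_+$, so its radius of convergence exceeds $h_+$. By the proof of Theorem~\ref{th:main}, $h_+^g$ is finite and continuous for $g$ slightly larger than $1$. Then \eqref{eq:gf} holds and is finite for some $g>1$. Since $\theta=0$, the tail of $|\C|$ is exponential.

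\smallskip\noindent\emph{Critical case $(\chi=1)$.}
Here $F_1=\Gamma^\infty$ and $\bar f\in\RV_{2/(2\alpha-1)}$. Hence
\[\int_{h_-}^{h_+}\frac{A^\infty(x)\sqrt{-\tau_1(x)}}{h_++\eta-x}\,dx\sim K\eta^{1/2}\bar f(\eta)^{-3/2}\bar f'(\eta)\sim\frac K\eta\sqrt{\frac{\eta}{\bar f(\eta)}} .\]
The integrand is nonnegative for $x>0$. By \eqref{eq:stieltjes},
\[N(t):=\int_{h_+-t}^{h_+}A^\infty\sqrt{-\tau_1}\ \in\RV_\rho,\qquad \rho=\frac12-\frac1{2\alpha-1}\in[0,1/6].\]

Put $\delta=h_+-h_+^g$. By Lemma~\ref{lem:ends}, $0\le h_-^g-h_-\le\delta$. At $x=h_+-t$ close to $h_+$, the integrand in \eqref{eq:gf} equals its value at $g=1$ times $\sqrt{(1-\delta/t)_+}\,(1+O(\delta))$. If $\q$ is bipartite, the other end contributes the same amount, by symmetry. On the rest of the cut $A^\infty$ is bounded, and the integral changes by $O(\delta)=o(N(\delta))$. Therefore
\[\E_\infty\big[1-g^{|\C|}\big]\sim K\int\Big(1-\sqrt{(1-\delta/t)_+}\Big)\,dN(t)\sim KN(\delta),\]
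by an integration by parts and Potter's bounds.

By Theorem~\ref{th:main} and Proposition~\ref{prop:class}, $\delta$ is in $\RV_{1/\alpha'}$ as a function of $1-g$. So the left side is regularly varying in $1-g$, with index
\[\frac\rho{\alpha'}=\frac{2\alpha-3}{2\alpha+3}\in[0,1).\]
The Tauberian theorem \cite[Corollary 8.1.7]{BGT} gives the tail of $|\C|$.

\smallskip\noindent\emph{Supercritical case $(\chi<1)$.}
Let $\ee$ be an explored map of a peeling process \cite{Budd,Cur}, with one hole of perimeter $l\geq1$. Write $\ee\subset\cc$ if $\cc$ is obtained by gluing a map with a boundary into the hole. This is a local property of $\cc$, and the filling is unique. The total weight of the maps containing $\ee$ is $\Pi_\ee\widetilde W_l$, where the monomial $\Pi_\ee$ collects the weights of the inner faces and vertices of $\ee$. Let $\Pi_\ee^\infty=\sum_kJ_k^\infty\partial_{J_k}\Pi_\ee$. Lemma~\ref{lem:lin}, and then \eqref{eq:finitec} with \eqref{eq:cyl}, give
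\begin{align*}
\P_\infty(\ee\subset\C)&=\Pi_\ee^\infty\,\widetilde W_l+\Pi_\ee\,p^{l/2}[y^{-l-1}]\Gamma^\infty,\\
\P_\infty(\ee\subset\C,\ |\C|<\infty)&=\Pi_\ee^\infty\,\widetilde W_l+\Pi_\ee\,p^{l/2}[y^{-l-1}]F_1 .
\end{align*}
Subtracting, and using Lemma~\ref{lem:RH} and \eqref{eq:thetacoef}, we get
\[\P_\infty\big(\ee\subset\C\ \big|\ |\C|=\infty\big)=\Pi_\ee\,\frac{p^{l/2}[y^{-l-1}]\Sigma_h}{p\,[y^{-3}]\Sigma_h}.\]
Apply the approximation by $\P_u$ to the critical sequence $\qt$, without percolation. It shows that the right side is the probability that the infinite $\qt$-Boltzmann map contains $\ee$.

That map is one-ended with finite faces. So a deterministic peeling exploration which fills in the finite holes reveals any ball around the root in finitely many steps. Hence the event that this ball takes a given value contains a disjoint union of events $\{\ee\subset\cdot\}$ which carries all its probability under the infinite $\qt$-Boltzmann law. The conditional law of $\C$ thus gives each value of the ball at least the same probability. Both are probability measures, so they coincide.\qed

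\end{document}
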